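\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\cost}{cost}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{The $L_p$-Distortion of Wasserstein Spaces of Point Clouds for $p>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $p$-Wasserstein distance between two clouds of $n$ points is the $\ell_p$-cost of an optimal matching, so $L_p$ is the natural space in which to try to represent it. We show that, for $p>2$, the space $L_p$ is essentially no better for this purpose than Hilbert space: the least distortion of an embedding into any $L_q$, $1\leq q<\infty$, is $n^{1/2-1/p+o(1)}$. This holds in every dimension at least two, and also for persistence diagrams with at most $n$ points. The lower bound comes from realizing the torus of a root lattice by planar clouds of almost linear size. The matching upper bound comes from a hierarchy of oblivious routings that depend stably on the cloud.
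\end{abstract}

\subjclass[2020]{46B85, 49Q22, 51F30, 55N31}
\keywords{Wasserstein distance, bi-Lipschitz distortion, root lattice, oblivious routing, persistence diagram}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Unordered finite sets of points are the values of Almgren's multiple-valued functions \cite{Alm,DLS}, the inputs of permutation-invariant learning algorithms \cite{BHS,DWT}, and the outputs of persistent homology. In each of these settings, one compares two sets by matching their points. Given a Hilbert space $X$ and $1\leq p\leq\infty$, let $\cA_p^n(X)$ be the quotient of $X^n$ by permutations, with the \emph{$p$-Wasserstein metric}
\[
W_p(x,y)=\min_{\sigma\in S_n}\big\|(|x_i-y_{\sigma(i)}|)_{i=1}^n\big\|_{\ell_p}.
\]
We call its elements \emph{clouds}. For a metric space $M$, we denote by $c_q(M)$ the infimal distortion of a bi-Lipschitz embedding of $M$ into an $L_q$-space.

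Sorting embeds $\cA_p^n(\R)$ isometrically into $\ell_p^n$. In higher dimensions, $W_1$ on a finite grid embeds into $L_1$ with distortion logarithmic in the size of the grid \cite{Cha,IT}. Andoni, Naor, and Neiman asked whether the perceived analogy between $p$-Wasserstein spaces and $L_p$-spaces can be put on a firm footing \cite[Section 1]{ANN}. A basic quantitative form of this question is how $c_p(\cA_p^n(\R^d))$ grows with $n$. As far as we know, the literature does not decide, for any $1<p<\infty$ and $d\geq2$, whether this growth is polynomial.

\subsection*{Our contributions}
Near a cloud of distinct points, $\cA_p^n(\R^d)$ is isometric to an open subset of a subspace of $L_p$. Hence, there is no local obstruction to an embedding into $L_p$. Our first main result gives a polynomial global obstruction, already in the plane.

\begin{theorem}\label{t:lower}
There is an absolute constant $c>0$ such that, for all $2<p\leq\infty$, $2\leq q<\infty$, and $n\geq2$,
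\[
c_q(\cA_p^n(\R^2))\geq \frac{c\,n^{1/2-1/p}}{\sqrt q\,(\log n)^{3/2}}.
\]
\end{theorem}

Our second main result shows that this exponent is sharp in every dimension. In particular, it depends neither on the dimension nor on $q$.

\begin{theorem}\label{t:exponent}
Let $X$ be a separable real Hilbert space of dimension at least two. If $1\leq p\leq\infty$, $1\leq q<\infty$, and $\max\{p,q\}\geq2$, then
\[
c_q(\cA_p^n(X))=n^{|1/2-1/p|+o(1)}.
\]
\end{theorem}

Thus, for $2<p<\infty$, the distortion of $W_p$ in $L_p$ has the same exponent as its distortion in Hilbert space. Since $W_p$ and $W_2$ agree up to the factor $n^{|1/2-1/p|}$, the upper bound in Theorem~\ref{t:exponent} reduces to the following estimate.

\begin{theorem}\label{t:hilbert}
For $n\geq3$, we have
\[
c_2(\cA_2^n(\R^d))\leq e^{C_d(\log n)^{2/3}(\log\log n)^{1/3}}
\quad\text{and}\quad
c_2(\cA_2^n(\ell_2))\leq e^{C(\log n)^{4/5}(\log\log n)^{1/5}}.
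\]
\end{theorem}

Let $\mathcal D_p^n$ be the space of persistence diagrams with at most $n$ points, with the $p$-Wasserstein distance. Here one minimizes over partial matchings, and an unmatched point costs its Euclidean distance to the diagonal.

\begin{corollary}\label{c:diagrams}
For $p$ and $q$ as in Theorem~\ref{t:exponent}, $c_q(\mathcal D_p^n)=n^{|1/2-1/p|+o(1)}$.
\end{corollary}

We do not determine the $o(1)$ terms, and the range in which both $p$ and $q$ are smaller than $2$ is not covered by our results.

\subsection*{Related work}
Almgren proved that $\cA_2^n(\R^d)$ has finite Euclidean distortion by sorting projections onto lines (see \cite{DLS}). Dym, Wellershoff, Tsoukanis, Levy, and Balan \cite{DWT} showed that maps of this form can achieve distortion $O(n^2)$ and cannot achieve distortion $o(\sqrt n)$. They also raised the question of other matching norms. Theirs is the best upper bound that we know of in the literature; see also \cite{And,CIM}. For $d\geq3$, the distortion is unbounded in $n$, as a consequence of \cite{ANN} (see \cite[Proposition 30]{BDM}). For $p=1$ in the plane, see \cite{NS}. Bate and Garcia Pulido \cite{BG} embedded diagrams with boundedly many points into Hilbert space by reducing to Almgren's theorem, and our deduction of Corollary~\ref{c:diagrams} is in the same spirit. Wagner \cite{Wag} showed that the full space of diagrams has no coarse embedding into Hilbert space for $p>2$. His obstruction comes from $\ell_p$, and so does not apply to the target $L_p$.

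Our proofs use several earlier ideas. Moving mass along chains of closely spaced points is the basic device of \cite{ANN}. Obtaining distortion bounds for a flat torus from its dual lattice is due to Khot and Naor \cite{KN}. The upper bound relies on a theorem of Schild, Rao, and Srivastava \cite{SRS} and on a minimax argument of the kind used for oblivious routing in \cite{ER}. The balance between the number of levels of a recursion and the loss per level is as in \cite{OR}. The reduction to low dimension is the random projection argument of \cite{Mat}.

\subsection*{Organization}
Section~\ref{s:prelim} contains the background that we need. We prove Theorem~\ref{t:lower} in Section~\ref{s:lower}, which is independent of the later sections. In Sections~\ref{s:routing} and~\ref{s:potentials}, we construct stable routings and turn them into maps to Hilbert space. In Section~\ref{s:cube}, we apply these maps to clouds in a cube. In Section~\ref{s:global}, we remove the bounds on diameter and dimension and prove the remaining results.

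\section{Preliminaries}\label{s:prelim}

In this section, we fix our notation and record three tools. The letter $C$ and the symbol $\lesssim$ refer to absolute constants. A dot denotes the derivative along a Lipschitz path, and statements about such derivatives hold almost everywhere.

We will use the Gaussian feature map $\gamma$, which sends a Hilbert space to the unit sphere of another one and satisfies $\la\gamma(a),\gamma(b)\ra=e^{-|a-b|^2/2}$. It is $1$-Lipschitz, and $\|\gamma(a)-\gamma(b)\|$ is comparable to $\min\{1,|a-b|\}$.

\subsection{Weighted norms}
Let $E$ be a finite set. A \emph{weight} is a vector $u\in(0,\infty)^E$. We write $\sum u=\sum_eu_e$ and $|f|_u^2=\sum_ef_e^2/u_e$. We reserve $\ell^2(u)$ for the dual norm $(\sum_eu_e\xi_e^2)^{1/2}$. Given an $E\times E$ matrix $H$, let $|H|$ be its entrywise absolute value and let
\[
\rho(H;u,v)=\max\{\,|\,|H|f\,|_v:|f|_u\leq1\}.
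\]
This is also the norm of $|H|^T\colon\ell^2(v)\to\ell^2(u)$. The next lemma is the Schur test, with the conventions $0/0=0$ and $x/0=\infty$ for $x>0$.

\begin{lem}\label{l:schur}
Consider the existence of a matrix $A\geq0$ with $\sum_eA_{e'e}\leq\alpha v_{e'}$ for all $e'$ and $u_e\sum_{e'}H_{e'e}^2/A_{e'e}\leq\alpha$ for all $e$. This condition implies $\rho(H;u,v)\leq\alpha$, and it holds if $\rho(H;u,v)<\alpha$.
\end{lem}

\begin{proof}
The first assertion is the Cauchy--Schwarz inequality. For the second, choose a matrix $T\geq v^{-1/2}|H|u^{1/2}$ with positive entries and norm less than $\alpha$. By the Perron--Frobenius theorem, there are positive vectors with $Tx\leq\alpha y$ and $T^Ty\leq\alpha x$. Take $A_{e'e}=v_{e'}T_{e'e}x_e/y_{e'}$.
\end{proof}

\subsection{Electrical projections}
The following is the main theorem of \cite{SRS}, stated there for the transfer impedance matrix $\kappa^{1/2}\Pi\kappa^{-1/2}$.

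\begin{thm}\label{t:srs}
Let $(V,\cE)$ be a finite oriented graph, let $\kappa$ be a weight on $\cE$, and let $\Pi$ be the orthogonal projection of $\ell^2(\kappa)$ onto the gradients of functions on $V$. Then $|\Pi|$ has norm at most $C\log^2|V|$ on $\ell^2(\kappa)$.
\end{thm}

\subsection{Stability of minimizers}

\begin{lem}\label{l:stable}
Let $\mathcal K\subset\R^I$ be closed and convex, and let $\lambda(\tau)$ be a Lipschitz path of parameters, defined on a compact interval. Let $z(\tau)$ minimize $\sum_i\phi_i(z_i,\lambda(\tau))$ over $\mathcal K$. Assume that $z(\tau)$ stays in a compact convex set on which the $\phi_i$ are smooth and $\partial_z^2\phi_i>0$. Then $z$ is Lipschitz and
\[
\sum_i\partial_z^2\phi_i\,\dot z_i^2\leq\sum_i\frac{(\partial_\lambda\partial_z\phi_i\cdot\dot\lambda)^2}{\partial_z^2\phi_i}.
\]
\end{lem}

\begin{proof}
Adding the optimality conditions for two minimizers $z,z'$, we get
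\[
\sum_i\big(\partial_z\phi_i(z_i',\lambda')-\partial_z\phi_i(z_i,\lambda)\big)(z_i'-z_i)\leq0.
\]
By strong convexity, $z$ is Lipschitz. Passing to the limit gives $\sum\partial_z^2\phi_i\,\dot z_i^2\leq-\sum(\partial_\lambda\partial_z\phi_i\cdot\dot\lambda)\dot z_i$, and we conclude by Cauchy--Schwarz.
\end{proof}

\section{Root lattices and the lower bound}\label{s:lower}

In this section, we join two reservoirs in the plane by $N$ parallel channels. Moving one point from one reservoir to the other has a definite cost. We will see that a map into $L_q$ can only record this move if it is sensitive to all $N$ channels at once.

Let $N=2^K\geq8$, and index the coordinates of $\R^N$ by the leaves of the complete binary tree of height $K$. For a node $v$ of height $k(v)$, let $x(v)$ be the sum of the coordinates of $x$ below $v$, and set
\[
\|x\|_*=\max_{v\neq\text{root}}2^{-k(v)/2}|x(v)|.
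\]
Let $H_0=\{x:\sum x_i=0\}$, let $L=H_0\cap\Z^N$ be the root lattice $A_{N-1}$, and let $\mathbb T=H_0/L$ with its Haar probability measure. Put $w=e_1-\frac1N(1,\dots,1)$, an element of order $N$ in $\mathbb T$.

\begin{prop}\label{p:poincare}
Let $2\leq q<\infty$. If $F\colon\mathbb T\to L_q$ satisfies $\|F(x)-F(x')\|\leq\|x-x'\|_*$ for all $x,x'\in H_0$, then
\[
\|F(\cdot+w)-F\|_{L_q(\mathbb T;L_q)}\lesssim\frac{\sqrt q\log N}{\sqrt N}.
\]
\end{prop}

\begin{proof}
Let $Bf=f(\cdot+w)-f$, and let $P_\tau f=\EE f(\cdot+\sqrt\tau g)$, where $g$ is a standard Gaussian vector in $H_0$. Since $\EE\|g\|_*\lesssim\sqrt{\log N}$,
\begin{equation}\label{e:heat}
\|F-P_\tau F\|\lesssim\sqrt{\tau\log N}.
\end{equation}

The characters of $\mathbb T$ are $e^{2\pi i\la y,x\ra}$, where $y\in H_0$ has all its coordinates congruent modulo $1$ to some $\vartheta\in\{0,\frac1N,\dots,\frac{N-1}N\}$. Write $\vartheta\equiv j/N$ with $|j|\leq N/2$. Then $\la y,w\ra\equiv j/N$. Summing the inequalities $(y_i-\vartheta)(y_i-\vartheta+1)\geq0$ gives
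\[
|y|^2\geq N\vartheta(1-\vartheta)\geq|j|/2.
\]
Hence, $P_\tau$ multiplies this character by at most $e^{-\tau|j|}$.

Let $\Lambda=q\log N$. For $6\Lambda/N\leq\tau\leq2\Lambda$, let $m=\lceil\Lambda/\tau\rceil\leq N/3$. Let $\mathcal V=2\mathcal F_{2m}-\mathcal F_m$ be the de la Vall\'ee Poussin kernel on $\R/\Z$, where $\mathcal F_m$ is the Fej\'er kernel, and define
\[
Vf=\frac1N\sum_{l=0}^{N-1}\mathcal V(l/N)f(\cdot+lw).
\]
The operator $V$ has norm at most $3$ on every $L_q(\mathbb T)$, and it fixes the characters with $|j|\leq m$. By Bernstein's inequality, $\|BV\|\leq\frac1N\int|\mathcal V'|\lesssim m/N$ on every $L_q(\mathbb T)$. The operator $(I-V)P_\tau$ has norm at most $4e^{-\Lambda}$ on $L_2$ and at most $4$ on $L_\infty$. By the Riesz--Thorin theorem, it has norm at most $4/N$ on $L_q$. Therefore,
\begin{equation}\label{e:BP}
\|BP_\tau\|_{L_q\to L_q}\lesssim\frac{\Lambda}{N\tau}.
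\end{equation}
By Fubini's theorem, the same bound holds on $L_q(\mathbb T;L_q)$.

Let $\tau_i=6\cdot2^i\Lambda/N$, and choose $I$ with $\Lambda\leq\tau_I\leq2\Lambda$. Then
\[
F=(F-P_{\tau_0}F)+\sum_{i<I}P_{\tau_i}(F-P_{\tau_i}F)+P_{\tau_I}F.
\]
Each point of $\mathbb T$ has a representative in $[-1,1]^N$, so $\|F-F(0)\|\leq\sqrt N$. Since $B$ annihilates constants, \eqref{e:heat} and \eqref{e:BP} give
\[
\|BF\|\lesssim\sqrt{\tau_0\log N}+\sum_{i<I}\frac{\Lambda\sqrt{\log N}}{N\sqrt{\tau_i}}+\frac1{\sqrt N}\lesssim\sqrt{\frac{\Lambda\log N}{N}}.\qedhere
\]
\end{proof}

To realize $\mathbb T$ with few points, we need two interlocking trees in the plane.

\begin{lem}\label{l:trees}
There are vertex-disjoint subgraphs $\Gamma^-,\Gamma^+$ of the grid $\Z^2$, and vertices $a^\pm(v)\in\Gamma^\pm$ for each node $v$, with the following properties:
\begin{enumerate}
\item For each leaf $v$, the vertices $a^-(v)$ and $a^+(v)$ are joined by an edge of $\Z^2$, called a \emph{rung}. The rungs are pairwise disjoint.
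\item If $v'$ is the parent of $v$, then $a^\pm(v)$ and $a^\pm(v')$ are joined by a path in $\Gamma^\pm$ of length at most $C2^{k(v)/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction on the height. We also require that the configuration lie in a rectangle $[0,b]\times[0,h]$, with the root of $\Gamma^-$ on its left side and the root of $\Gamma^+$ on its right side. For height zero, take a single rung.

Given such a configuration, stack two copies inside $[0,b]\times[0,2h+1]$. Add to $\Gamma^-$ the column $\{-1\}\times[0,2h+2]$ and the row $[-1,b+1]\times\{2h+2\}$. Add to $\Gamma^+$ the column $\{b+1\}\times[-1,2h+1]$ and the row $[-1,b+1]\times\{-1\}$. Join each old root by one edge to the adjacent column, place the new roots on the two rows, and rotate by a right angle. The side lengths change from $(b,h)$ to $(2h+3,b+2)$, so they are $O(2^{k/2})$ after $k$ steps. The new paths have length $O(b+h+1)$.
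\end{proof}

\begin{prop}\label{p:clouds}
Let $n=(2K+13)N-6$. There is a map $\mu$ from $\{x\in\R^N:|\sum x_i|\leq1\}$ to clouds of $n$ points in $\R^2$, invariant under $L$, such that
\[
W_p(\mu(x),\mu(x'))\lesssim n^{1/p}\|x-x'\|_*
\quad\text{and}\quad
W_p(\mu(x),\mu(x+e_1))\geq\tfrac12\ \text{ for }x\in H_0.
\]
\end{prop}

\begin{proof}
We call the rungs and the paths of Lemma~\ref{l:trees} \emph{channels}, and we orient them from the root of $\Gamma^-$ toward the root of $\Gamma^+$. A channel belonging to the node $v$ is assigned the flow $\varphi=x(v)$ and the integer $m=2^{k(v)}$. Parametrize it by $[0,1]$ at constant speed, and put points at the parameters $(l+\varphi-\lfloor\varphi\rfloor)/m$, for $0\leq l<m$. At each $a^\pm(v)$, put
\[
3+\sum_{\text{incoming}}\lfloor\varphi\rfloor-\sum_{\text{outgoing}}\lfloor\varphi\rfloor
\]
further points. The net flow is zero at each node other than the roots, and it is $\pm\sum x_i$ at the roots, so this number is non-negative. The total number of points is $2KN+N+6(2N-1)=n$.

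When a flow $\varphi$ increases through an integer, one point arrives at the head of its channel and one point leaves the tail. Thus, $\mu$ is continuous. Along a segment, each point has speed at most $C2^{k(v)/2}|\dot x(v)|/2^{k(v)}\lesssim\|\dot x\|_*$. This proves the first estimate.

The cloud $\mu(x)$ depends only on the fractional parts of the flows and on $\sum x_i$. Hence, $\mu$ is invariant under $L$, and $\mu(x+e_1)$ is obtained from $\mu(x)$ by moving one point from the root of $\Gamma^-$ to the root of $\Gamma^+$. Let $S^-$ consist of $\Gamma^-$ and the points of $\mu(x)$ on rungs with parameter less than $1/2$. Let $S^+$ consist of $\Gamma^+$ and the remaining points on rungs. Each rung carries one point, so $S^-$ and $S^+$ are at distance at least $1/2$. Both clouds lie in $S^-\cup S^+$, and they have different numbers of points in $S^-$. The second estimate follows.
\end{proof}

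\subsection*{Proof of Theorem~\ref{t:lower}}
We may assume that $n$ is large. Choose $N$ maximal with $(2K+13)N-6\leq n$, so that $N\gtrsim n/\log n$, and put any remaining points at the root of $\Gamma^-$. This preserves both estimates in Proposition~\ref{p:clouds}. Suppose that $f\colon\cA_p^n(\R^2)\to L_q$ is $1$-Lipschitz and has a $D$-Lipschitz inverse. Since $\|e_1-w\|_*\leq N^{-1/2}$, every $x\in H_0$ satisfies
\[
\|f(\mu(x+w))-f(\mu(x))\|\geq\frac1{2D}-\frac{Cn^{1/p}}{\sqrt N}.
\]
Applying Proposition~\ref{p:poincare} to a multiple of $f\circ\mu$, we obtain $1/D\lesssim n^{1/p}\sqrt q\,(\log N)/\sqrt N$. \qed

\section{Stable routings}\label{s:routing}

In this section and the next, $E$ is a set with at most $N$ elements and $Z\subset\R^E$ is a subspace. One should think of $\R^E$ as a space of flows and of $Z$ as the space of cycles. We write $\|f\|_u=\min_{z\in Z}|f+z|_u$, and $A\equiv A'$ if the range of $A-A'$ lies in $Z$. We fix
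\[
\Lambda=(\log N)^4,\quad J=\big\lceil(\log N/\log\Lambda)^{1/3}\big\rceil,\quad\sigma=\Lambda^{4J},\quad B=\sigma^4N^{8/J},\quad K=8\sigma B.
\]
We assume that $N$ exceeds a large absolute constant. In particular, $K\leq N$.

\begin{defn}\label{d:regular}
A weight $c$ is \emph{regular} if, for each $a\in[0,\infty)^E$, there are $\tilde a\in[0,\infty)^E$ and a projection $M$ with kernel $Z$ such that
\[
\sum\tilde a\leq\Lambda\sum a\quad\text{and}\quad\rho(M;c+a,c+\tilde a)\leq\Lambda.
\]
We let $\cC$ be the set of regular weights in $[1/N,N]^E$.
\end{defn}

For a matrix $R$, let $\ell_e(R)=\sum_{e'}|R_{e'e}|$.

\begin{lem}\label{l:minimax}
Let $c\in\cC$, $\beta\geq0$, and $v=c+\beta$. There are matrices $R,H$ with $RZ=0$, $R+H\equiv I$, $\rho(H;v,c)\leq\Lambda$, and
\[
\sum_ev_e\ell_e(R)^2\leq2\Lambda^3\sum\beta,\qquad\max_e\ell_e(R)\leq2\Lambda^{3/2}.
\]
\end{lem}

\begin{proof}
The pairs $(R,H)$ satisfying all the conditions but the last form a compact convex set. By the minimax theorem, it suffices to find, for each probability vector $b$ on $E$, such a pair with $\sum b_e\ell_e(R)\leq2\Lambda^{3/2}$.

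Apply Definition~\ref{d:regular} to $a=\beta+(\sum\beta)b$. Let $R=\frac{\tilde a}{c+\tilde a}M$ and $H=\frac c{c+\tilde a}M$, where the fractions are diagonal matrices. Then $\rho(H;v,c)\leq\Lambda$. The vector $\ell(R)$ is the image of $\tilde a/(c+\tilde a)$ under $|M|^T$, so
\[
\sum_e(c_e+a_e)\ell_e(R)^2\leq\Lambda^2\sum\tilde a\leq2\Lambda^3\sum\beta.
\]
This gives both remaining inequalities. Note that $R=0$ if $\beta=0$.
\end{proof}

We need to choose such routings in a way that depends stably on the weights. Let $\mathcal S$ be the set of numbers $\pm2^l$ with $1\leq2^l\leq2N^4$. For an array $\theta=(\theta_{e',e,s})$ indexed by $E\times E\times\mathcal S$, put
\[
R(\theta)_{e'e}=\sum_ss\,\theta_{e',e,s},\qquad V_e(\theta)=\sum_{e',s}s^2|\theta_{e',e,s}|.
\]
In a sum such as $\sum u\theta$, the weight $u$ carries the index $e$.

\begin{prop}\label{p:routing}
To each $c\in\cC$ and $\omega\geq0$ with $\sum\omega\leq N^5$ one can assign a positive array $\theta$ such that, with $u=c+\omega$, the following assertions hold:
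\begin{enumerate}
\item $R(\theta)Z=0$, and $V_e(\theta)\leq\sigma$ for all $e$.
\item $\sum u\theta\leq\sigma^2(1+\sum\omega)$.
\item $\|f-R(\theta)f\|_c\leq2\sigma\|f\|_u$ for all $f\in\R^E$.
\item Along any Lipschitz path of pairs $(c,\omega)$, the array $\theta$ is Lipschitz and
\[
\sum u\,\dot\theta^2/\theta\leq\sigma B\,\Theta,\quad\text{where }\Theta=|\dot c|_c^2+|\dot u|_u^2.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eps=N^{-20}$ and $\sigma_k=\Lambda^{4k}$. We construct arrays $\theta_k\geq\eps$, for $0\leq k\leq J$, which satisfy (1), (2), and (4) with $\sigma_k$ in place of $\sigma$, together with the following property:
\begin{equation}\label{e:overload}
\begin{gathered}
\text{there are $H$ and $\beta\geq0$ with }R(\theta_k)+H\equiv I,\quad\rho(H;u,c+\beta)\leq\sigma_k,\\
\text{and }\textstyle\sum\beta\leq N^{-8k/J}\sum\omega+kN^{-3}.
\end{gathered}
\end{equation}
For $k=J$, we get $\beta\leq1/N\leq c$, which gives (3). For $k=0$, take $\theta_0$ constant equal to $\eps$, $H=I$, and $\beta=\omega$. Now let $\theta=\theta_k$ be given, and put $\sigma'=\Lambda^2\sigma_k$.

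\smallskip\noindent\emph{Step 1: A convex program.}
Let $\mathcal K$ be the set of quadruples $(t,r,L,Y)$, where $t$ and $r\geq\eps$ are arrays and $L,Y\in\R^E$, such that $R(t+r)Z=0$, $V_e(t)+V_e(r)\leq\sigma'$ for all $e$, and there are matrices $H'$ and $A\geq0$ with
\[
R(t+r)+H'\equiv I,\qquad\sum_eA_{e'e}\leq L_{e'},\qquad\sum_{e'}(H'_{e'e})^2/A_{e'e}\leq Y_e.
\]
This set is closed, convex, and independent of $(c,\omega)$. Put $y_0=20\log N$ and $h(y)=\log(1+e^{y-y_0})$. We minimize over $\mathcal K$ the non-negative, strictly convex, coercive function
\begin{equation}\label{e:program}
\sum u\Big[\frac{(t-\theta)^2}\theta+r\Big(1+\log\frac r\eps\Big)\Big]+B\sum_ec_e\,h\Big(\frac{L_e}{\sigma'c_e}\Big)+B\sum_eu_e\exp\Big(\frac{u_eY_e}{\sigma'}-y_0\Big).
\end{equation}

\smallskip\noindent\emph{Step 2: The value of the minimum.}
Take $H,\beta$ from \eqref{e:overload}, and take $R_1,H_1$ from Lemma~\ref{l:minimax} for this $\beta$. Let $X=R_1(I-R(\theta))=R_1H$. Then
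\[
XZ=0,\qquad R(\theta)+X+H_1H\equiv I,\qquad\rho(H_1H;u,c)\leq\Lambda\sigma_k.
\]
The first formula for $X$ gives $\ell_e(X)\leq4\Lambda^{3/2}\sigma_k$. The second gives $\ell(X)\leq|H|^T\ell(R_1)$, and hence $\sum u_e\ell_e(X)^2\leq2\sigma_k^2\Lambda^3\sum\beta$.

Let $s_e$ be the largest element of $\mathcal S$ not exceeding $\max\{1,1/\ell_e(X)\}$. Define $r$ by adding $|X_{e'e}|/s_e$ to the constant array $\eps$ at the index $(e',e,\pm s_e)$, the sign being that of $X_{e'e}$. Then $R(r)=X$ and $V_e(r)\leq2+\ell_e(X)$. The mass added in column $e$ is at most $2\ell_e(X)^2+N^{-8}$. By Lemma~\ref{l:schur}, the quadruple $(\theta,r,\sigma'c,\sigma'/u)$ belongs to $\mathcal K$. Evaluating \eqref{e:program} there shows that the minimum is at most
\begin{equation}\label{e:value}
\Lambda^5\sigma_k^2\Big(\sum\beta+N^{-3}\Big).
\end{equation}

\smallskip\noindent\emph{Step 3: Pointwise bounds.}
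From now on, $(t,r,L,Y)$ is the minimizer. If an entry of $t$ is positive, we may decrease it and increase the same entry of $r$ equally. If it is negative, we may increase it and the entry of $r$ with opposite $s$ equally. Both moves stay in $\mathcal K$. Since $1+\log(r/\eps)\lesssim\log N$, optimality gives
\begin{equation}\label{e:t}
|t|\leq\Lambda\theta/2.
\end{equation}
Next, fix $e$. Replace column $e$ of $H'$ by column $e$ of $I-R(t+r)$, which has $\ell_1$-norm at most $2\sigma'$. Replace column $e$ of $A$ by $2u_e$ times the absolute value of this new column. We may then take $Y_e=\sigma'/u_e$, provided that we increase $\sum L$ by at most $4\sigma'u_e$. As $h'\leq1$, the second sum in \eqref{e:program} grows by at most $4Bu_e$. Hence, optimality gives
\begin{equation}\label{e:Y}
\exp(u_eY_e/\sigma'-y_0)\leq5.
\end{equation}

\smallskip\noindent\emph{Step 4: The new array.}
Let $\bar\theta_{e',e,s}=\theta_{e',e,-s}$, and define
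\[
\theta_{k+1}=r+t+\Lambda(\theta+\bar\theta).
\]
By \eqref{e:t}, $\theta_{k+1}\geq r+\Lambda(\theta+\bar\theta)/2$. Moreover, $R(\theta_{k+1})=R(t+r)$ and $V_e(\theta_{k+1})\leq\sigma'+2\Lambda\sigma_k$, which proves (1). The sum $\sum u\theta_{k+1}$ is at most $3\Lambda\sum u\theta$ plus \eqref{e:value}, which proves (2).

Let $\beta'_e=c_eh(L_e/\sigma'c_e)$. By \eqref{e:value}, $\sum\beta'\leq N^{-8/J}(\sum\beta+N^{-3})$. Since $y\leq y_0+h(y)$, we have $L\leq\sigma'y_0(c+\beta')$. Together with \eqref{e:Y} and Lemma~\ref{l:schur}, this yields $\rho(H';u,c+\beta')\leq\sigma'(y_0+2)\leq\sigma_{k+1}$. Thus, \eqref{e:overload} holds for $k+1$.

\smallskip\noindent\emph{Step 5: Stability.}
We apply Lemma~\ref{l:stable} with parameters $(c,u,\theta)$. The second derivatives in $t$ and $r$ are $2u/\theta$ and $u/r$. Let $y$ denote $L_e/\sigma'c_e$ or $u_eY_e/\sigma'$, as appropriate. For the variables $t$, $r$, $L$, and $Y$, the terms on the right-hand side of that lemma are at most constant multiples of
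\[
\Lambda^2\Big(\theta\frac{\dot u^2}u+u\frac{\dot\theta^2}\theta\Big),\qquad\Lambda^2r\frac{\dot u^2}u,\qquad By^2h''(y)\frac{\dot c^2}c,\qquad B(2+y)^2e^{y-y_0}\frac{\dot u^2}u,
\]
respectively. Here we have used \eqref{e:t} in the first expression. Now $y^2h''(y)\lesssim y_0^2$ for all $y\geq0$, the last expression is controlled by \eqref{e:Y}, and the columns of $\theta$ and $r$ have mass at most $\sigma'\leq B$. Therefore,
\[
\sum u\Big(\frac{\dot t^2}\theta+\frac{\dot r^2}r\Big)\lesssim\Lambda^2\Big(\sum u\frac{\dot\theta^2}\theta+B\Theta\Big).
\]
By the lower bound on $\theta_{k+1}$ and Cauchy--Schwarz, the same estimate holds for $\sum u\dot\theta_{k+1}^2/\theta_{k+1}$. This proves (4) with $\sigma_{k+1}$.
\end{proof}

\section{Random potentials}\label{s:potentials}

In this section, we compose the routings of Proposition~\ref{p:routing} to obtain a map into Hilbert space. The map will detect the quantity
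\[
\cost_c(f)=\inf\big\{|g|_c^2+\|g'\|_{\ell_1}:f-g-g'\in Z\big\}.
\]

\begin{prop}\label{p:abstract}
There are a map $\Psi$ from $\cC\times\R^E$ to a Hilbert space and a number $D\leq\exp(C(\log N)^{2/3}(\log\log N)^{1/3})$ such that the following assertions hold:
\begin{enumerate}
\item The image of a Lipschitz path $(c,f)$ has length at most $D\int(|\dot c|_c+\|\dot f\|_c)$.
\item If $\|f-f'\|_{\ell_2}\leq N^3$, then $\cost_c(f-f')\leq D\big(\|\Psi(c,f)-\Psi(c',f')\|^2+1\big)$ for all $c,c'\in\cC$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $c$, we define weights $a^j$ and random vectors $U^j_e\in Z^\perp$, for $0\leq j\leq J$ and $e\in E$. Let $a^0_e=N^3$, and let $U^0_e$ be $N^{-3}$ times the orthogonal projection of the $e$-th basis vector onto $Z^\perp$.

Given level $j$, apply Proposition~\ref{p:routing} with $\omega=a^j/K$. Write $R_j=R(\theta)$, and set
\[
a^{j+1}_{e'}=\sum_{e,s}u_e\theta_{e',e,s},\qquad\lambda_{e',e,s}=a^j_e\theta_{e',e,s}/a^{j+1}_{e'}.
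\]
Take a Poisson process on $E\times\mathcal S$ with intensity $\lambda_{e',\cdot,\cdot}$, whose total mass is at most $K$. Mark each point $(e,s)$ with an independent copy $\xi$ of $U^j_e$, and let $U^{j+1}_{e'}$ be the sum of the vectors $s\xi$. We have $\sum a^{j+1}\leq N^{-8/J}\sum a^j+\sigma^2$. Hence, the construction is well defined and $\sum a^J\leq1+J\sigma^2$.

All these random vectors take values in one countable group, which does not depend on $c$. Let $\nu_c(j,e,\xi)=a^j_e\,\mathbb P(U^j_e=\xi)$, and define
\[
\Psi(c,f)(j,e,\xi,g)=\sqrt{\nu_c(j,e,\xi)}\;e^{ig\la\xi,f\ra}.
\]
We regard this as an element of $L_2$ for the counting measure in $(j,e,\xi)$ and the standard Gaussian measure in $g\in\R$. All the losses below are at most $(C\sigma)^{CJ}K^C$, which has the required size by the choice of $J$.

\smallskip\noindent\emph{Step 1: Dependence on $f$.}
Let $f^j_e=a^j_e\,\EE\la U^j_e,f\ra$ and $Q_j=\sum_ea^j_e\,\EE\la U^j_e,f\ra^2$. Then $f^0-f\in Z$ and $Q_0\leq\|f\|_c^2$. The formulas for the mean and variance of a Poisson sum give
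\[
f^{j+1}=R_jf^j\quad\text{and}\quad Q_{j+1}\leq|R_jf^j|^2_{a^{j+1}}+\sigma Q_j.
\]
By Cauchy--Schwarz, $|R_jg|^2_{a^{j+1}}\leq\sigma|g|_u^2\leq\sigma|g|_c^2$ for every $g$. Since $R_jZ=0$, it follows that $Q_{j+1}\leq\sigma\|f^j\|_c^2+\sigma Q_j$. By Proposition~\ref{p:routing}(3), $\|f^{j+1}\|_c\leq3\sigma\|f^j\|_c$. Thus, $\sum_jQ_j\leq(C\sigma)^{CJ}\|f\|_c^2$. This bounds $\|\Psi(c,f'+f)-\Psi(c,f')\|^2$ for every $f'$.

\smallskip\noindent\emph{Step 2: Dependence on $c$.}
Consider a Lipschitz path $c$, and let $A_j=|\dot a^j|^2_{a^j}$. At level $j$, Cauchy--Schwarz gives $\Theta\leq2|\dot c|_c^2+A_j/K$ and
\[
A_{j+1}\leq2\sum\theta\,\dot u^2/u+2\sum u\,\dot\theta^2/\theta\leq4\sigma B\Theta=K\Theta/2.
\]
As $A_0=0$, induction shows that $A_j\leq2K|\dot c|_c^2$ and $\sum u\dot\theta^2/\theta\leq K|\dot c|_c^2$ at every level.

Let $h^j_e$ be the upper metric speed, in $\ell_2$, of the square root of the law of $U^j_e$. Put $I_j=\sum_ea^j_e(h^j_e)^2$, so that $I_0=0$. The laws of two Poisson processes with intensities $\lambda$ and $\lambda'$ have Hellinger affinity $\exp(-\|\sqrt\lambda-\sqrt{\lambda'}\|^2/2)$. So their Hellinger distance is at most $\|\sqrt\lambda-\sqrt{\lambda'}\|$, and it does not increase under push-forward. Applying this to the marked processes, we see inductively that the square roots of the laws are Lipschitz along the path and that
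\[
(h^{j+1}_{e'})^2\lesssim\sum_{e,s}\lambda_{e',e,s}\big((\dot\lambda_{e',e,s}/\lambda_{e',e,s})^2+(h^j_e)^2\big).
\]
Multiplying by $a^{j+1}_{e'}$ and summing, we get
\[
I_{j+1}\lesssim\sigma I_j+\sigma A_j+K\sum u\,\dot\theta^2/\theta+KA_{j+1}\lesssim\sigma I_j+K^2|\dot c|_c^2.
\]
The squared speed of $\sqrt{\nu_c}$ is at most $C\sum_j(A_j+I_j)$. Together with Step 1, this proves (1).

\smallskip\noindent\emph{Step 3: The lower bound.}
Comparing absolute values pointwise gives $\|\Psi(c,f')-\Psi(c',f')\|\leq\|\Psi(c,f)-\Psi(c',f')\|$. Hence, we may assume that $c'=c$. Let $\chi$ be the nearest-point projection of $\R$ onto $[-1,1]$, let $X^j_e=\la U^j_e,f-f'\ra$, and set
\[
\hat f^j_e=a^j_e\,\EE\chi(X^j_e),\qquad\Delta_j=\sum_ea^j_e\,\EE\chi(X^j_e)^2.
\]
Integrating in $g$ shows that $\sum_j\Delta_j\lesssim\|\Psi(c,f)-\Psi(c,f')\|^2$. Also, $|\hat f^j|^2_{a^j}\leq\Delta_j$ and $u\geq a^j/K$, so Proposition~\ref{p:routing}(3) gives
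\begin{equation}\label{e:quad}
\|\hat f^j-R_j\hat f^j\|_c^2\leq4\sigma^2K\Delta_j.
\end{equation}

For $|s|\geq1$, we have $|s\chi(x)-\chi(sx)|\leq s^2\chi(x)^2$ and $\chi(sx)^2\leq s^2\chi(x)^2$. For any finite family of numbers,
\[
\Big|\chi\Big(\sum y_i\Big)-\sum\chi(y_i)\Big|\leq2\Big(\sum|\chi(y_i)|\Big)^2,
\]
since the left-hand side vanishes if $\sum|\chi(y_i)|<1$. For a Poisson process of total intensity at most $K$, the expectation of $(\sum|\chi(y_i)|)^2$ is at most $(1+K)\EE\sum\chi(y_i)^2$. Applying these facts to the sum that defines $X^{j+1}_{e'}$, we obtain
\begin{equation}\label{e:lin}
\|\hat f^{j+1}-R_j\hat f^j\|_{\ell_1}\lesssim K\sum_ea^j_eV_e(\theta)\,\EE\chi(X^j_e)^2\leq K\sigma\Delta_j.
\end{equation}

Finally, $|X^0_e|\leq1$, so $\hat f^0-(f-f')\in Z$. Write
\[
\hat f^0=\sum_{j<J}(\hat f^j-R_j\hat f^j)+\sum_{j<J}(R_j\hat f^j-\hat f^{j+1})+\hat f^J.
\]
Assertion (2) follows from \eqref{e:quad}, \eqref{e:lin}, and $\|\hat f^J\|_{\ell_1}\leq\sum a^J\leq1+J\sigma^2$.
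\end{proof}

\section{Point clouds in a cube}\label{s:cube}

In this section, we encode a cloud in $[0,2^S]^d$ by a regular weight and a flow, where $S$ is a large integer and $n\leq2^S$. We take $N=2^{C_1dS}$ for a sufficiently large absolute constant $C_1$.

\subsection{Addresses}
An \emph{address} is a sequence $z=(z_0,\dots,z_S)$ of \emph{digits} $z_k\in2^k\Z^d\cap[0,2^S]^d$ with $|z_k-z_0|_\infty\leq2^k$. Let $V$ be the set of addresses, so that $|V|\leq2^{4dS}$. We join $z$ to $z'$ by an oriented edge of \emph{type} $k$ if $z'$ is obtained from $z$ by adding $2^k$ to one coordinate of $z_k$. Let $\cE$ be the set of edges, and let $k(e)$ be the type of $e$.

\begin{lem}\label{l:paths}
If two addresses have the same digits above $i$, where $0\leq i\leq S$, then they are joined by a path with $\sum_e4^{k(e)}\lesssim d4^i$.
\end{lem}

\begin{proof}
We treat one coordinate at a time. Move $z_0$ toward $z_0'$ by at most $2^{i+2}$ unit steps. The constraints for the digits above $i$ hold throughout, because they hold at both ends. If the next step would violate the constraint for some $k\leq i$, then $|z_k-z_0|=2^k$, and we first replace $z_k$ by $z_0$. This happens at most $2^{i+2-k}+1$ times. At the end, each $z_k$ is within two steps of $z_k'$.
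\end{proof}

For $i\leq k$, a \emph{bundle} of level $i$ and type $k$ is a maximal set of edges of type $k$ whose tails, and likewise whose heads, share the digits $i,\dots,S$. Bundles of level $0$ are single edges. A bundle $\eps$ with $i<k$ lies in a unique bundle $\eps^+$ of level $i+1$. Bundles with $i=k$ are called \emph{roots}.

Let $E$ be the set of all bundles, with different levels counted separately. Define $\Phi\colon\R^\cE\to\R^E$ by
\[
(\Phi F)_\eps=2^{i+k}\sum_{e\in\eps}F_e,
\]
where $i$ and $k$ always denote the level and type of $\eps$. Let $Z$ be the image of the cycle space under $\Phi$. Then $\xi\in Z^\perp$ if and only if $\Phi^T\xi$ is a gradient. For a function $m$ on $\cE$, we write $m(\eps)=\sum_{e\in\eps}m_e$.

\begin{prop}\label{p:regular}
For every weight $m$ on $\cE$, the weight $c_\eps=4^im(\eps)$ on $E$ is regular.
\end{prop}

\begin{proof}
Let $a\geq0$ be given, and let $\EE_\eps$ denote the average over $\eps$ with respect to $m$. For $\eta\in\R^\cE$, define
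\[
(T\eta)_\eps=2^{-i-k}(\EE_\eps\eta-\EE_{\eps^+}\eta),
\]
omitting the second term for roots. The sum telescopes, so $\Phi^TT=I$. Let $\Pi$ be the projection of Theorem~\ref{t:srs}, for a weight $\kappa$ to be chosen, and define $M$ by
\[
M^T\xi=\xi+T(\Pi\eta-\eta),\qquad\eta=\Phi^T\xi.
\]
Then $M^T$ is a projection onto $Z^\perp$, so $M$ is a projection with kernel $Z$. We will bound the entries of $M^T\xi$ by non-negative linear combinations of the $|\xi_\eps|$. Such bounds also hold for $|M^T||\xi|$. Put $\bar\eta=\Phi^T|\xi|$ and $\bar g=|\Pi|\bar\eta$.

First, for every $\eps$,
\begin{equation}\label{e:first}
|T(\Pi\eta-\eta)|_\eps\leq2^{-i-k}(\EE_\eps+\EE_{\eps^+})(\bar g+\bar\eta).
\end{equation}
Now suppose that $\eps$ is not a root. If $e,e'\in\eps^+$, then their tails share the digits above $i$, and so do their heads. The difference of the values of a gradient on $e$ and $e'$ is a signed sum of its values along two paths given by Lemma~\ref{l:paths}. Averaging over $e$ and $e'$, we find coefficients $w_{\eps,b}\geq0$, depending only on $m$, such that
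\begin{equation}\label{e:second}
|T\Pi\eta|_\eps\leq2^{-i-k}\sum_{b\in\cE}w_{\eps,b}\,\bar g_b,\qquad\sum_b4^{k(b)}w_{\eps,b}\lesssim d4^i.
\end{equation}
In $(T\eta)_\eps$, the contributions of $\eps^+$ and of the bundles of higher level cancel. Thus,
\begin{equation}\label{e:third}
|T\eta|_\eps\leq\sum_{\eps'}w'_{\eps,\eps'}|\xi_{\eps'}|,\qquad
w'_{\eps,\eps'}=2^{i'-i}\Big(\frac{m(\eps'\cap\eps)}{m(\eps)}+\frac{m(\eps')}{m(\eps^+)}\Big),
\end{equation}
where $\eps'$ runs over the bundles of level $i'\leq i$ inside $\eps^+$. Note that $\sum_{\eps'}w'_{\eps,\eps'}\leq4$.

For a root $\eps$, let $w_{\eps,b}=m_b/m(\eps)$ if $b\in\eps$, and let $w_{\eps,b}=0$ otherwise. We now define
\[
m'_b=\sum_\eps4^{-i}a_\eps w_{\eps,b},\qquad\kappa_b=4^{-k(b)}(m_b+m'_b),\qquad\tilde a_\eps=a_\eps+4^im'(\eps)+\sum_{\eps'}a_{\eps'}w'_{\eps',\eps}.
\]
Then $\sum_b4^{k(b)}m'_b\lesssim d\sum a$, and hence $\sum\tilde a\lesssim d\sum a$. Each edge lies in at most $S+1$ bundles, so
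\[
\sum\kappa\bar\eta^2\leq(S+1)\sum_\eps4^i(m+m')(\eps)\,\xi_\eps^2\leq(S+1)\sum(c+\tilde a)\xi^2.
\]
By Theorem~\ref{t:srs}, $\sum\kappa\bar g^2\lesssim(dS)^4\sum\kappa\bar\eta^2$.

By Jensen's inequality, the right-hand side of \eqref{e:first} has squared $\ell^2(c)$-norm at most $CS\sum\kappa(\bar g+\bar\eta)^2$. Its restriction to the roots has squared $\ell^2(a)$-norm at most $\sum\kappa(\bar g+\bar\eta)^2$. On the other bundles, Cauchy--Schwarz bounds the squared $\ell^2(a)$-norms of the right-hand sides of \eqref{e:second} and \eqref{e:third} by $Cd\sum\kappa\bar g^2$ and $4\sum\tilde a\xi^2$. Altogether, $|M^T|\colon\ell^2(c+\tilde a)\to\ell^2(c+a)$ has norm at most $C(dS)^3\leq\Lambda$.
\end{proof}

\subsection{The weight and the flow of a cloud}
Let $\psi(s)=\cos^2(\pi s/2)$ for $|s|\leq1$, and $\psi(s)=0$ otherwise. A point $y\in[0,2^S]^d$ determines a probability distribution on addresses,
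\[
P_z(y)=\prod_{l=0}^S\prod_{j=1}^d\psi\big((y_j-z_{l,j})/2^l\big).
\]
Suppose that the edge $e=(z,z')$ changes the coordinate $(k,j)$. Let $\psi_z$ and $\psi_{z'}$ be the factors of $P_z$ and $P_{z'}$ with this index, and let $O_e$ be the product of the other factors. Put $b_e(y)=O_e\psi_z\psi_{z'}$. If $y$ moves, then $\dot P(y)$ is the boundary of the flow
\[
F_e=\pi2^{-k}\dot y_j\,O_e\sqrt{\psi_z\psi_{z'}}.
\]
Summing $b_e$ or $F_e$ over a bundle of level $i$ simply removes the factors with $l<i$.

For a cloud $\mathbf y=(y^1,\dots,y^n)$, let $m_e=N^{-1}+\sum_rb_e(y^r)$, and let $c(\mathbf y)\in\cC$ be the corresponding weight from Proposition~\ref{p:regular}. Let $f(\mathbf y)$ be the image under $\Phi$ of the flow, on a fixed spanning tree, whose boundary is $\sum_r(P(y^r)-P(0))$. Then $\|f(\mathbf y)\|_{\ell_2}\leq N$.

\begin{lem}\label{l:speed}
Along a segment of clouds, $|\dot c|_c+\|\dot f\|_c\lesssim(dS)^2|\dot{\mathbf y}|$.
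\end{lem}

\begin{proof}
Modulo $Z$, the vector $\dot f$ is the image under $\Phi$ of the sum of the flows $F$ of the individual points. By Cauchy--Schwarz,
\[
\|\dot f\|_c^2\leq\sum_r\sum_\eps4^k\frac{F(\eps)^2}{b(\eps)}(y^r),\qquad
|\dot c|_c^2\leq4\sum_r\sum_\eps4^i\Big(\frac{\mathrm d}{\mathrm d\tau}\sqrt{b(\eps)(y^r)}\Big)^2.
\]
Fix $r$ and $(i,k,j)$, and recall that the translates of $\psi$ sum to one. The corresponding terms in the first sum add up to at most $\pi^2(\dot y^r_j)^2$. In the second sum, $\sqrt{b(\eps)}$ is a product of at most $d(S+1)$ factors, each of which is $C2^{-i}$-Lipschitz, and each factor is non-zero for at most two values of its index. By the product rule and Cauchy--Schwarz, the corresponding terms add up to at most $C(dS)^2|\dot y^r|^2$. There are at most $d(S+1)^2$ triples $(i,k,j)$.
\end{proof}

\begin{lem}\label{l:test}
For clouds $\mathbf y,\mathbf y'$ in the cube,
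\[
W_2(\mathbf y,\mathbf y')^2\lesssim d^3\big(\cost_{c(\mathbf y)}(f(\mathbf y')-f(\mathbf y))+n\big).
\]
\end{lem}

\begin{proof}
Label the points by an optimal matching. Put $v^r=y'^r-y^r$ and $W^2=\sum|v^r|^2$. We first construct a $C^{1,1}$ potential by Moreau regularization, as in \cite{LL}. The matching is cyclically monotone, so there is a convex function $\varphi$ with $y'^r\in\partial\varphi(y^r)$ for all $r$ \cite[Theorem 24.8]{Roc}. Define
\[
\zeta(x)=\min_y\big(\varphi(y)+\tfrac12|2x-y|^2\big)-|x|^2.
\]
Then $\nabla\zeta(x)=2x-2\operatorname{prox}_\varphi(2x)$. This map is $2$-Lipschitz, and it equals $v^r$ at the midpoint of $y^r$ and $y'^r$. Therefore,
\begin{equation}\label{e:zeta}
\zeta(y'^r)-\zeta(y^r)\geq\tfrac12|v^r|^2,\qquad|\nabla\zeta(y^r)|,\ |\nabla\zeta(y'^r)|\leq2|v^r|.
\end{equation}

Let $A=1000\sqrt d$. For an address $z$, let $t=t(z)$ be the largest $k\geq1$ with $|\nabla\zeta(z_k)|\geq A2^k$, and let $t=0$ if there is none. Since $|\nabla\zeta|\leq3\sqrt d\,2^S$ on the cube, we have $t<S$. Comparing with $z_{t+1}$ gives $|\nabla\zeta(z_t)|\leq3A2^t$. Put $U(z)=\zeta(z_t)$. If $P_z(y)>0$, then $|z_t-y|\leq\sqrt d\,2^t$, so
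\begin{equation}\label{e:stop}
2^t\leq1+2|\nabla\zeta(y)|/A\quad\text{and}\quad|U(z)-\zeta(y)|\leq\tfrac1{100}|\nabla\zeta(y)|^2+Cd.
\end{equation}

Consider an edge $(z,z')$ of type $k$. If $\max\{t(z),t(z')\}\neq k$, then $U(z)=U(z')$. Suppose that this maximum is $k$. If $k\geq2$, then $|\nabla\zeta(z_{k-1})|\geq A2^k-3\sqrt d\,2^k\geq A2^{k-1}$. So both indices are at least $k-1$, as is trivially the case for $k\leq1$. It follows that $U(z')-U(z)$ is constant on each bundle of type $k$ and level $\max\{k-1,0\}$, and that it is $O(d4^k)$. Hence, $\nabla U=\Phi^T\xi$ for a vector $\xi$ supported on these bundles, with $\|\xi\|_\infty\lesssim d$.

If $\xi_\eps\neq0$ and $b(\eps)(y)>0$, then $2^k\leq1+2|\nabla\zeta(y)|/A$ by \eqref{e:stop}. For a fixed level and type, $\sum_\eps b(\eps)(y)\leq d$. Together with \eqref{e:zeta}, this gives $\sum c(\mathbf y)\xi^2\lesssim d^3(W^2+n)$. On the other hand, \eqref{e:zeta} and \eqref{e:stop} give
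\[
\la\xi,f(\mathbf y')-f(\mathbf y)\ra=\sum_r\la U,P(y'^r)-P(y^r)\ra\geq W^2/4-Cdn.
\]
If $f(\mathbf y')-f(\mathbf y)-g-g'\in Z$, then the left-hand side is at most $(\sum c\xi^2)^{1/2}|g|_c+\|\xi\|_\infty\|g'\|_{\ell_1}$. The lemma follows.
\end{proof}

Applying Proposition~\ref{p:abstract} to $(c(\mathbf y),f(\mathbf y))$, we obtain the following result from Lemmas~\ref{l:speed} and~\ref{l:test}.

\begin{prop}\label{p:cube}
For $n\leq2^S$, there is a $D$-Lipschitz map $F$ from clouds of $n$ points in $[0,2^S]^d$, with the metric $W_2$, to a Hilbert space such that
\[
W_2(\mathbf y,\mathbf y')^2\leq D\big(\|F(\mathbf y)-F(\mathbf y')\|^2+n\big),\qquad D\leq e^{C(dS)^{2/3}(\log(dS))^{1/3}}.
\]
\end{prop}

\section{Arbitrary scales and dimensions}\label{s:global}

In this section, we assemble the maps of Proposition~\ref{p:cube} over all scales and complete the proofs of our results.

\begin{prop}\label{p:global}
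If $n$ is large and $d\leq(\log n)^{1/3}$, then
\[
c_2(\cA_2^n(\R^d))\leq\exp\big(C(d\log n)^{2/3}(\log\log n)^{1/3}\big).
\]
\end{prop}

\begin{proof}
Let $P=n^{20}$, and let $s$ range over the integer powers of $P$. Take $S$ minimal with $2^S\geq2P^8$, and let $D\leq n$ be the bound in Proposition~\ref{p:cube}. We rescale the map of that proposition and precompose it with the nearest-point projection onto a cube. For each $k\leq n$, this gives a permutation-invariant $1$-Lipschitz map on $(\R^d)^k$ which separates clouds $y,y'$ in $[-P^3s,P^3s]^d$ by at least $W_2(y,y')/D^2-\delta$, where $\delta=s/P^4$.

Convolve this map with the product of $kd$ copies of a standard mollifier supported in $[-\delta,\delta]$. The result $F_{k,s}$ is still invariant and $1$-Lipschitz. It differs from the original map by at most $n\delta$, and its derivative is $(Cn^2/\delta)$-Lipschitz. Put
\[
G_{k,s}(y)=s\gamma(F_{k,s}(y)/s)-s\gamma(F_{k,s}(0)/s).
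\]

For $0\leq j<P$, tile $\R^d$ by cubes of side $P^2s$, shifted by $jPs(1,\dots,1)$. Given a tile $Q$ and $x\in(\R^d)^n$, let $x_Q$ be the cloud of the points of $x$ in $Q$, translated to have mean zero, and let
\[
\chi_Q(x)=\min\Big\{1,\Big(\frac{\min_i\operatorname{dist}(x_i,\partial Q)}{Ps}-1\Big)_+\Big\}.
\]
Let $G(x)$ be the orthogonal sum, over $s$, $j$, and the non-empty tiles $Q$, of the vectors $P^{-1/2}\chi_Q(x)G_{k,s}(x_Q)$, where $k$ is the number of points of $x_Q$. We use a separate Hilbert space for each $(s,j,Q,k)$. Finally, let $T(x)$ be the sorted vector of the numbers $\la g,x_i\ra$, regarded as an $L_2$-function of a standard Gaussian vector $g\in\R^d$. The map $T$ is $1$-Lipschitz. We claim that $G\oplus T$ has distortion $O(D^2)$.

Given $x$ and $t>0$, join $i$ and $i'$ if $|x_i-x_{i'}|\leq t$, and call the resulting components \emph{$t$-classes}. Let $E_t$ be the orthogonal projection of $(\R^d)^n$ that averages over the $t$-classes. Let $\ell(t)$ be the total length of the edges of length at most $t$ in a minimum spanning tree of $x$. Each $t$-class has diameter at most $\ell(t)$.

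\smallskip\noindent\emph{Step 1: The upper bound.}
Let $x$ move with velocity $v$. Wherever the term of $Q$ is not locally zero, the set of indices in $Q$ is locally constant. It is a union of $t$-classes for $t=s/P^6$, and it lies in one $P^3s$-class. Let $v_Q$ be the restriction of $v$ to this set, minus its mean.

The cloud $E_tx_Q$ is fixed by all permutations within $t$-classes. Hence, the derivative of $F_{k,s}$ there factors through $E_t$. Since $|x_Q-E_tx_Q|\leq\sqrt n\,\ell(t)$, the speed of $G_{k,s}(x_Q)$ is at most
\[
|E_tv_Q|+Cn^3P^4\,\frac{\ell(s/P^6)}s\,|v|.
\]
The vector $E_{P^3s}v$ is constant on the indices in $Q$. So, for each $j$,
\[
\sum_s\sum_Q|E_{s/P^6}v_Q|^2\leq\sum_s|(E_{s/P^6}-E_{P^3s})v|^2\leq9|v|^2,
\]
because the projections are nested. The derivative of $\chi_Q$ contributes at most
\[
\frac{C|v|}{Ps}\min\{s,\sqrt n\,\ell(P^3s)\}.
\]
Summing geometric series, one for each edge of the spanning tree, we get
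\[
\sum_s\frac{\ell(s/P^6)}s\leq\frac{2n}{P^6},\qquad\sum_s\min\Big\{1,\frac{\sqrt n\,\ell(P^3s)}s\Big\}\lesssim n.
\]
There are at most $n$ non-empty tiles for each $(s,j)$, so the two error terms total at most $|v|$. Thus, every partial sum of $G$ is $C$-Lipschitz. As $G(0)=0$, the map $G$ is well defined and $C$-Lipschitz.

\smallskip\noindent\emph{Step 2: The lower bound.}
Let $x'=x+v$ be optimally matched to $x$, and choose $s$ with $s/P<|v|\leq s$. For at least half of the shifts $j$, all the points of $x$ are at distance at least $3Ps$ from the walls of the tiling. For such $j$, the cutoffs equal one at $x$ and $x'$, matched points lie in the same tile, and each $Ps$-class lies in one tile. Restriction and translation preserve the optimality of a matching, so $W_2(x_Q,x'_Q)=|v_Q|$. Moreover, $\sum_Q|v_Q|^2\geq|v-E_{Ps}v|^2$. It follows that
\[
\|G(x)-G(x')\|\gtrsim D^{-2}|v-E_{Ps}v|-3n^{3/2}\delta\geq D^{-2}|v-E_{Ps}v|-|v|/P^2.
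\]

Outside an event of probability $O(n^2/\sqrt P)$, we have $|g|\leq\sqrt P$ and $|\la g,x_i-x_{i'}\ra|>2\sqrt Ps$ for all $i,i'$ in different $Ps$-classes. In that case, each class occupies the same positions in the two sorted vectors. Their squared distance is then at least $\sum_i\la g,(E_{Ps}v)_i\ra^2$. This random variable has mean $|E_{Ps}v|^2$ and second moment at most $3|E_{Ps}v|^4$, so $\|T(x)-T(x')\|\gtrsim|E_{Ps}v|$. The two lower bounds together give $\|(G\oplus T)(x)-(G\oplus T)(x')\|\gtrsim|v|/D^2$.
\end{proof}

\subsection*{Proof of Theorem~\ref{t:hilbert}}
For bounded $n$, the distortion is bounded by \cite{DWT}. Thus, the first estimate follows from Proposition~\ref{p:global}.

For the second, let $\Gamma$ be a Gaussian random linear map from $\ell_2$ to $\R^d$ with $\EE|\Gamma z|^2=|z|^2$. Let $F$ be a $1$-Lipschitz embedding of $\cA_2^n(\R^d)$ into Hilbert space. The map $x\mapsto F(\Gamma x)$, viewed as an $L_2$-function of $\Gamma$, is $1$-Lipschitz on $\cA_2^n(\ell_2)$. We have $\mathbb P(|\Gamma z|<\epsilon|z|)\leq(\sqrt e\,\epsilon)^d$. Hence, with probability at least $1/2$, none of the $n^2$ differences $x_i-x'_j$ is contracted by a factor greater than $Cn^{2/d}$. On that event, $W_2(\Gamma x,\Gamma x')\gtrsim n^{-2/d}W_2(x,x')$. Therefore,
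\[
c_2(\cA_2^n(\ell_2))\lesssim n^{2/d}\,c_2(\cA_2^n(\R^d)).
\]
Take $d=\lceil(\log n/\log\log n)^{1/5}\rceil$ and apply Proposition~\ref{p:global}. \qed

\subsection*{Proof of Theorem~\ref{t:exponent}}
The identity map from $\cA_p^n(X)$ to $\cA_2^n(X)$ has distortion at most $n^{|1/2-1/p|}$, and Hilbert space embeds isometrically into $L_q$. So Theorem~\ref{t:hilbert} gives the upper bound.

The lower bound is trivial for $p=2$, and it follows from Theorem~\ref{t:lower} for $p>2$ and $q\geq2$. In the remaining cases, either $q<2<p$ or $p<2\leq q$. Small perturbations of $n$ distinct points along a line form an isometric copy of a ball in $\ell_p^n$. By the differentiation theorem of Heinrich and Mankiewicz \cite{HM}, an embedding of this ball into $L_q$ yields a linear embedding of $\ell_p^n$ into $L_q^{**}$ with no larger distortion. The latter space has cotype $2$ in the first case and type $2$ in the second. Applying the corresponding inequality to the standard basis gives distortion at least $n^{|1/2-1/p|}/C_q$. \qed

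\subsection*{Proof of Corollary~\ref{c:diagrams}}
Both lower bounds above use only clouds in a bounded subset of the plane. Translating this subset far from the diagonal $\Delta$ embeds these clouds isometrically into $\mathcal D_p^n$.

For the upper bound, comparison of norms on $\R^{2n}$ reduces us to $p=2$. Let $\varrho$ be the distance to $\Delta$, and let $\delta(x,y)=\min\{|x-y|,\varrho(x)+\varrho(y)\}$. Pad each diagram to exactly $n$ points with points of $\Delta$. The optimal $\ell_2$-matching cost for $\delta$ then lies between the distance in $\mathcal D_2^n$ and $\sqrt2$ times that distance. By Theorem~\ref{t:hilbert}, it suffices to embed the pseudometric $\delta$ into Hilbert space with bounded distortion.

Choose a Lipschitz function $\chi$ supported in $[1/4,4]$ and equal to one on $[1/2,2]$, and set
\[
\iota(x)=\varrho(x)\oplus\bigoplus_{k\in\Z}2^k\chi(\varrho(x)/2^k)\,\gamma(x/2^k).
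\]
At most five terms of the sum are non-zero at any point, so $\iota$ is $C$-Lipschitz. It vanishes on $\Delta$, and hence it is $C$-Lipschitz for $\delta$. Suppose that $\varrho(y)\leq\varrho(x)$. If $\varrho(y)\leq\varrho(x)/2$, the first coordinate separates $x$ and $y$ by at least $\delta(x,y)/3$. Otherwise, the term with $2^k\leq\varrho(x)<2^{k+1}$ separates them by at least a constant multiple of $\min\{2^k,|x-y|\}\geq\delta(x,y)/4$. \qed

\end{document}
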